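\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\bS}{\mathbf S}
\newcommand{\bV}{\mathbf V}
\newcommand{\bM}{\mathbf M}
\newcommand{\sT}{\mathsf T}
\newcommand{\sX}{\mathsf X}
\newcommand{\ov}{\overline}

\title[Sharp global nonlinear smoothing for the 2D NLS]{Sharp almost sure global nonlinear smoothing for the 2D NLS below the energy space}
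\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the defocusing cubic NLS on the two-dimensional torus with Gaussian data of covariance $(1-\Delta)^{-s}$. For every $s>1$ we show that, almost surely, the gauged solution differs from the free evolution by a term in $H^{s_1}$ for all $s_1<s-\frac12$, globally in time and with polynomial growth. The exponent $s-\frac12$ is optimal. This closes the gap $1<s\leq2$ left open by Sun and Tzvetkov. The main step is the quantitative quasi-invariance of these measures for all $s>1$, which we derive from concentration of measure and from the symplectic structure of the linearized flow. Higher powers are treated as well.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nonlinear smoothing for the periodic NLS}
This article concerns the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
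i\partial_tu+\Delta u=|u|^{2m-2}u,\qquad u|_{t=0}=\phi,
\end{equation}
with an integer $m\geq2$, posed on $\T^2=\R^2/(2\pi\Z)^2$. We normalize $dx$ to have total mass one. The flow $\Phi_t$ preserves $\|u\|_{L^2}$ and the energy
\[
H[u]=\frac12\int_{\T^2}|\nabla u|^2dx+\frac1{2m}\int_{\T^2}|u|^{2m}dx.
\]
By Bourgain \cite{Bo93}, the problem is locally well-posed in $H^\sigma$ for $\sigma>s_c:=1-\frac1{m-1}$, and hence globally well-posed in $H^1$. In the cubic case, Herr and Kwak obtained global solutions in the whole subcritical range.

\begin{thm}[{\cite[Theorem 1.1]{HK}}]\label{thm:HK}
Let $m=2$ and $\sigma>0$. Then \eqref{NLS} is globally well-posed in $H^\sigma(\T^2)$. If $\|\phi\|_{L^2}\leq M$, then
\[
\|u\|_{L^4([0,1]\times\T^2)}^4\leq C(\sigma,M)\big(1+\log^+\|\phi\|_{H^\sigma}\big).
\]
\end{thm}

Given a solution, define the phase $\theta$ and the nonlinear part $w=w[\phi]$ by
\begin{equation}\label{defw}
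\theta(t):=m\int_0^t\!\int_{\T^2}|u|^{2m-2}dx\,dt',\qquad u(t)=\e^{-i\theta(t)}\big(\e^{it\Delta}\phi+w(t)\big).
\end{equation}
For $m=2$ one has $\theta(t)=2t\|\phi\|_{L^2}^2$. One speaks of \emph{nonlinear smoothing} when $w$ is more regular than $\phi$. Erdo\u gan and Tzirakis \cite{ET} proved that this always happens for the cubic equation on the circle with data in $H^\sigma$, $\sigma>0$. Sun and Tzvetkov \cite{ST} conjectured that it fails in higher dimensions, and verified the failure on $\T^2$ for the cubic term of the Picard expansion. We confirm it on $\T^2$ for the solution itself.

\begin{prop}\label{prop:lack}
Let $m\geq2$ and $\rho>s_c$. There is $\phi\in H^\rho(\T^2)$ such that $w\notin L^2([0,T];H^{r}(\T^2))$ for every $r>\rho$ and every $T>0$ in the lifespan.
\end{prop}

\subsection{Nonlinear smoothing for Gaussian initial data}
Let $\mu_s$ be the law of
\[
\phi^\omega(x)=\sum_{k\in\Z^2}\frac{g_k(\omega)}{\langle k\rangle^s}\e^{ik\cdot x},\qquad\langle k\rangle=(1+|k|^2)^{1/2},
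\]
where the $g_k$ are independent standard complex Gaussians with $\E|g_k|^2=1$. Almost surely, $\phi^\omega\in H^\sigma$ if and only if $\sigma<s-1$. In particular the energy is infinite for $s\leq2$.

For the cubic equation, Bourgain \cite{Bo96} proved almost sure smoothing at $s=1$, after Wick ordering. In that case the Gibbs measure propagates the smoothing to all times. For $s>1$, Compaan, Luc\`a and Staffilani \cite{CLS} proved that $w\in H^{s_1}$, $s_1<s-\frac12$, for short times. A short time result for the quintic equation is due to Eceizabarrena and Merino \cite{EM}. Sun and Tzvetkov \cite{ST} reached all times for $m=2$ and $s>2$, and asked whether the same holds for $1<s\leq2$. Our first theorem answers this question.

\begin{thm}\label{thm:smoothing}
Assume that $m=2$ and $s>1$, or that $m\geq3$ and $s>2$. Let $s_1<s-\frac12$. There is $C_0=C_0(m,s,s_1)$ such that for $\mu_s$-almost every $\phi$:
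\begin{itemize}
\item[(i)] $w\in C(\R;H^{s_1}(\T^2))$, and $\|w(t)\|_{H^{s_1}}\leq C(\phi)(1+|t|)^{C_0}$ for all $t\in\R$;
\item[(ii)] $w\notin L^2([0,T];H^{s-\frac12}(\T^2))$ for every $T>0$.
\end{itemize}
\end{thm}

It is a consequence of the next statement, which covers every measure $\mu_s$ carried by a subcritical Sobolev space.

\begin{thm}\label{thm:lifespan}
Let $m\geq2$, $s_c<\sigma<\min(1,s-1)$ and $s_1<s-\frac12$. There is $C_0$ such that for $\mu_s$-almost every $\phi$, and every $T>0$ in the lifespan of the solution, $w\in C([0,T];H^{s_1})$ and
\[
\sup_{[0,T]}\|w(t)\|_{H^{s_1}}\leq C(\phi)\Big(1+T+\sup_{[0,T]}\|u(t)\|_{H^\sigma}\Big)^{C_0},
\]
whereas $w\notin L^2([0,T];H^{s-\frac12})$. The same holds for negative times.
\end{thm}

\begin{rem}
To obtain polynomial growth for $m=2$ and $s\leq2$, we need a polynomial bound on $\|u(t)\|_{H^\sigma}$ for small $\sigma>0$. We deduce it from Theorem \ref{thm:HK} in the appendix. For $m\geq3$ and $1+s_c<s\leq2$ we do not prove that the solutions are global.
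\end{rem}

\begin{rem}
The analysis of high--low interactions in \cite{DNY} already indicates that the gain should not exceed half a derivative; see also \cite{EM}. Part (ii) proves this for the solution and excludes the endpoint.
\end{rem}

\subsection{Quantitative quasi-invariance below the energy space}
The study of quasi-invariant Gaussian measures for Hamiltonian PDEs goes back to Tzvetkov \cite{Tz}. For \eqref{NLS}, quasi-invariance of $\mu_s$ with $L^q$ bounds on the densities was proved for $s>2$ by Sun and Tzvetkov \cite{ST} and, independently, by Tolomeo and Visciglia \cite{TV}. For low regularity results in dimension one see \cite{DT,FT,Kn}. Singular evolution in energy-critical and supercritical regimes is the subject of \cite{Coe}.

Let $\Sigma_{R,t}$ be the set of $\phi\in H^\sigma$ whose solution exists between the times $0$ and $t$ and has $H^\sigma$ norm at most $R$ there.

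\begin{thm}\label{thm:qi}
Let $m\geq2$ and $s_c<\sigma<\min(1,s-1)$. For all $R\geq1$ and $t\in\R$, the measure $(\Phi_t)_*(\mathbf1_{\Sigma_{R,t}}\mu_s)$ has a density $\varrho_{R,t}$ with respect to $\mu_s$. There is $C=C(m,s,\sigma)$ such that
\[
\|\varrho_{R,t}\|_{L^q(d\mu_s)}\leq\exp\Big(C\big(qR(1+|t|)\big)^C\Big),\qquad1\leq q<\infty.
\]
In particular, for the cubic equation, $(\Phi_t)_*\mu_s$ and $\mu_s$ are equivalent for all $s>1$ and $t\in\R$.
\end{thm}

\begin{rem}
A set $\{H[\phi]\leq\lambda\}$ is contained in $\Sigma_{R,t}$ for some $R=R(\lambda)$ and all $t$. For $s>2$ we thus obtain a bound of the same form as in \cite{ST}, with no weight on the Gaussian measure.
\end{rem}

The proofs in \cite{ST,TV} construct modified energies. We work instead with the linearized flow, which we feed into the Poincar\'e and logarithmic Sobolev inequalities; Section \ref{sec:steps} gives an outline. Several ingredients come from earlier work. Expressing the density through the increment of the $H^s$ norm along the flow follows Debussche and Tsutsumi \cite{DT}, and iterating short time density bounds follows Forlano and Tolomeo \cite{FT}. Conditioning on the frequencies below $N^{1-\delta}$, and drawing a cancellation from unitarity, are ideas of Deng, Nahmod and Yue \cite{DNY}. Hilbert--Schmidt conditions on the differential go back to Ramer \cite{Ra}. The passage from local to global smoothing is Bourgain's argument \cite{Bo96}, as adapted in \cite{ST}.

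\section{The truncated flow and the transported Gaussian measure}\label{sec:flow}

The symmetry $u(t)\mapsto\ov u(-t)$ preserves $\mu_s$, so we only consider positive times.

\subsection{Notation and local theory}
The letters $L,M,N,n$ denote dyadic integers. We write $\Pi_N$ for the projector onto the frequencies $|k|\leq N$, and $\Pi_Q$ for the projector onto a set $Q$ of frequencies. Set $P_1=\Pi_1$ and $P_N=\Pi_N-\Pi_{N/2}$ for $N\geq2$. A function of $k$ is identified with the corresponding Fourier multiplier. The Fourier coefficients of $u$ are $u_k$, its space-time Fourier transform is $\widetilde u(\xi,k)$, and $\sT_y$ is the translation by $y$. We put $u^+=u$ and $u^-=\ov u$.

All Hilbert spaces are regarded as \emph{real} spaces. In particular $L^2$ carries the product $(f,g)=\operatorname{Re}\int f\ov g\,dx$. Adjoints, differentials $D$ and Hilbert--Schmidt norms refer to the real structure. Let
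\[
\|u\|_{X^{\rho,b}}^2=\sum_k\int_\R\langle k\rangle^{2\rho}\langle\xi+|k|^2\rangle^{2b}|\widetilde u(\xi,k)|^2d\xi.
\]
Fix $\eta\in C_c^\infty(\R)$ equal to $1$ on $[0,1]$, and set
\[
\cS_0h=\eta(t)\e^{it\Delta}h,\qquad\cI F=\eta(t)\int_0^t\e^{i(t-t')\Delta}F(t')dt'.
\]
For $\frac12<b<1$, the maps $\cS_0:H^\rho\to X^{\rho,b}$ and $\cI:X^{\rho,b-1}\to X^{\rho,b}$ are bounded, and $X^{\rho,b}\subset C_b(\R;H^\rho)$.

We use the Strichartz estimates of \cite{Bo93} in the following form. For $4\leq q<\infty$ and $\epsilon>0$ there is $b'<\frac12$ such that, for every square $Q$ of side $N$,
\begin{equation}\label{Str}
\|\Pi_Qu\|_{L^q(\R\times\T^2)}\lesssim N^{1-\frac4q+\epsilon}\|u\|_{X^{0,b'}}.
\end{equation}
The usual statement has $b'>\frac12$. One lowers $b'$ by interpolating with the Sobolev bound $N^{1-2/q}\|u\|_{X^{0,1/2-1/q}}$.

\begin{lem}\label{lem:product}
\textup{(a)} Let $\rho>s_c$. Then $X^{\rho,\frac12}\subset L^{4m-4}(\R\times\T^2)$. There is $\gamma_0(\rho)>0$ such that for every interval $I$ with $|I|\leq1$,
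\[
\Big\|\mathbf1_I\prod_{j=1}^{2m-2}u_j^\pm\Big\|_{H^{\gamma_0}(\R\times\T^2)}\lesssim|I|^{\gamma_0}\prod_j\|u_j\|_{X^{\rho,\frac12}}.
\]
\textup{(b)} For $\gamma>0$ there is $b'(\gamma)\in(\frac14,\frac12)$ such that $\|Vv^\pm\|_{X^{0,-b'}}\lesssim\|V\|_{L^2_tH^\gamma_x}\|v\|_{X^{0,b'}}$.
\end{lem}

\begin{proof}
(a) Since $s_c=1-\frac4{4m-4}$, the embedding follows from \eqref{Str}. Likewise there are $q>4m-4$ and $\gamma_1>0$ with $X^{\rho-2\gamma_1,\frac12-\gamma_1}\subset L^q$. Hence, for space-time translations with $|y|\leq1$,
\[
\|\sT_yu_j-u_j\|_{L^q}\lesssim|y|^{\gamma_1}\|u_j\|_{X^{\rho,\frac12}}.
\]
Define $r$ by $\frac1r+\frac{2m-2}q=\frac12$. Then $\|\mathbf1_I\|_{L^r}=|I|^{1/r}$ and $\|\sT_y\mathbf1_I-\mathbf1_I\|_{L^r}\lesssim(|I||y|)^{1/2r}$. H\"older's inequality gives the claim for any $\gamma_0<\min(\gamma_1,\frac1{2r})$.

(b) In $\iint P_NV\,v_1^\pm v_2^\pm$, decompose $v_1$ and $v_2$ along frequency squares of side $N$. Each square interacts with $O(1)$ others. By \eqref{Str} with $q=4$, the integral is $O(N^{2\epsilon}\|P_NV\|_{L^2}\|v_1\|_{X^{0,b'}}\|v_2\|_{X^{0,b'}})$. Take $2\epsilon<\gamma$ and sum over $N$.
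\end{proof}

For $0<\rho<1$ and $\omega(k)=1+\min(N^{\rho-1}|k|,|k|^\rho)$, Plancherel's theorem gives, uniformly in $N$ and for any real $b$,
\begin{equation}\label{diff}
\|\omega F\|_{X^{0,b}}^2\sim\|F\|_{X^{0,b}}^2+\int_{y\in\R^2,\,|y|\leq1/N}\|\sT_yF-F\|_{X^{0,b}}^2\frac{dy}{|y|^{2+2\rho}}.
\end{equation}

Let $s,\sigma,s_1$ be as in Theorem \ref{thm:lifespan}. (For Theorem \ref{thm:qi}, take $s_1=0$.) We fix, in this order,
\begin{gather*}
\sigma_0=\tfrac12(s_c+\sigma),\qquad\gamma=\min\big(\tfrac12\gamma_0(\sigma_0),\sigma-\sigma_0\big),\\
\beta=\min\Big(\frac\gamma{100},\frac{1-2b'(\gamma)}4,\frac{s-\frac12-s_1}6\Big),\qquad b=\frac12+2\beta,\qquad\delta=\frac\beta{4s}.
\end{gather*}
Let $L(N)$ be the largest dyadic integer not exceeding $N^{1-\delta}$. Then $1-b\geq b'(\gamma)$ and
\begin{equation}\label{param}
2-2s\leq2+s_c-2s\leq-4\gamma,\qquad(N/L(N))^{4s}\lesssim N^\beta.
\end{equation}
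For $R\geq1$, the notation $A\lesssim_RB$ means $A\leq CR^CB$. Constants may depend on the parameters above. They never depend on $R$, on the dyadic scales, on the datum, or on the time $\tau$ introduced below.

Lemma \ref{lem:product} and \eqref{diff} with $N=1$ yield
\begin{equation}\label{multi}
\Big\|\mathbf1_I\prod_{j=1}^{2m-1}u_j^\pm\Big\|_{X^{\rho,b-1}}\lesssim|I|^\gamma\prod_j\|u_j\|_{X^{\rho,b}},\qquad\rho\in\{\sigma_0,\sigma\}.
\end{equation}
Let $\tau_R=C^{-1}R^{-C}$ with $C$ large, let $0<\tau\leq\tau_R$, and put $I=[0,\tau]$. For $\phi\in\Pi_nL^2$ with $\|\phi\|_{H^\rho}\lesssim R$, the contraction principle solves
\begin{equation}\label{fixed}
u=\cS_0\phi-i\cI\Pi_n\big(\mathbf1_I|u|^{2m-2}u\big),\qquad\|u\|_{X^{\rho,b}}\lesssim R.
\end{equation}
On $I$, this is the Galerkin approximation of \eqref{NLS}, which is a finite dimensional Hamiltonian system. The same construction with $n=\infty$ gives the solution of \eqref{NLS}. Let $B_R$ be the closed ball of radius $R$ in $H^\sigma$. For $\phi\in B_R$, the solution of \eqref{fixed} with datum $\Pi_n\phi$ converges in $X^{\sigma,b}$, as $n\to\infty$, to the solution with $n=\infty$ and datum $\phi$.

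\subsection{The conditioned measure}
Unless stated otherwise, $n$ is finite and $u$ is given by \eqref{fixed}. The measure $\mu_{s,n}=(\Pi_n)_*\mu_s$ is proportional to $\e^{-\|\phi\|_{H^s}^2}d\phi$. Consider the convex set
\[
K_R=\{\phi\in\Pi_nL^2:\ \|P_N\phi\|_{H^\sigma}\leq R\text{ for all }N\}.
\]
It contains $\Pi_nB_R$, and $\|\phi\|_{H^{\sigma_0}}\lesssim R$ on it. From now on $\E$ is the expectation under $\mu_{s,n}$ \emph{conditioned on} $K_R$. Under this law the blocks $P_N\phi$ are independent. The law is also invariant under all rotations $\phi_k\mapsto\e^{i\vartheta_k}\phi_k$.

\begin{prop}[Energy increment]\label{prop:energy}
Let $F(\phi)=\|u(\tau)\|_{H^s}^2-\|\phi\|_{H^s}^2$. Then $\E\,\e^{qF}\leq\exp(C(qR)^C)$ for all $q\geq1$.
\end{prop}

\subsection{Quasi-invariance and bounds on the density}
\begin{proof}[Proof of Theorem \ref{thm:qi}, assuming Proposition \ref{prop:energy}]
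Let $\psi:H^\sigma\to[0,1]$ be continuous and let $q\geq2$. Liouville's theorem gives $\int_{K_R}\psi(u(\tau))\e^{-F}d\mu_{s,n}\leq\int\psi\,d\mu_{s,n}$. By H\"older's inequality,
\[
\int_{K_R}\psi(u(\tau))\,d\mu_{s,n}\leq\Big(\int\psi\,d\mu_{s,n}\Big)^{1-\frac1q}\big(\E\,\e^{(q-1)F}\big)^{\frac1q}.
\]
Let $n\to\infty$. Then approximate the indicator of a Borel set $A$ by such functions $\psi$, in $L^1$ of the measure $\mu_s+(\Phi_\tau)_*(\mathbf1_{B_R}\mu_s)$. This gives
\[
\mu_s(B_R\cap\Phi_\tau^{-1}A)\leq\e^{C(qR)^C}\mu_s(A)^{1-\frac1q}.
\]
Now let $t>0$, $q\geq1$, $J=\lceil t/\tau_R\rceil$ and $\tau=t/J$. Put $A_0=A$ and $A_{j+1}=B_R\cap\Phi_\tau^{-1}A_j$, so that $\Sigma_{R,t}\cap\Phi_t^{-1}A\subset A_J$. Apply the last bound $J$ times, with $2qJ$ in place of $q$. Since $(1-\frac1{2qJ})^J\geq1-\frac1{2q}$,
\begin{equation}\label{transport}
\mu_s(\Sigma_{R,t}\cap\Phi_t^{-1}A)\leq\Theta\,\mu_s(A)^{1-\frac1{2q}},\qquad\Theta=\exp\big(C(qR(1+t))^C\big).
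\end{equation}
Thus $\varrho_{R,t}$ exists and $\mu_s(\varrho_{R,t}>y)\leq(\Theta/y)^{2q}$. It follows that $\|\varrho_{R,t}\|_{L^q}\leq2\Theta$.

If $m=2$, then $\bigcup_R\Sigma_{R,t}=H^\sigma$ by Theorem \ref{thm:HK}. Hence $(\Phi_{\pm t})_*\mu_s\ll\mu_s$, which gives the equivalence.
\end{proof}

\subsection{Main steps of the estimate of the increment}\label{sec:steps}
Let $1=\sum_N\varphi_N$ be a smooth, nonnegative, radial Littlewood--Paley partition, with $\varphi_N$ supported in $N/2\leq|k|\leq2N$ for $N\geq2$. Then $F=\sum_NF_N$, where
\[
F_N=N^{2s}\big[(f_Nu(\tau),u(\tau))-(f_N\phi,\phi)\big],\qquad f_N(k)=N^{-2s}\langle k\rangle^{2s}\varphi_N(k).
\]
Each of the two terms of $F_N$ has size $N^2$. We must bound their difference from above by a negative power of $N$. To do so we freeze the frequencies below $L(N)$.
\begin{itemize}
\item Section \ref{sec:linear} shows that the differential $\bS$ of the flow almost commutes, in Hilbert--Schmidt norm, with multipliers at frequency $N$.
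\item Section \ref{sec:mean} bounds the conditional mean of $F_N$ by the Poincar\'e inequality with its sharp constant. Because $\bS$ is symplectic, the terms of order zero and one in the commutators cancel.
\item Section \ref{sec:fluct} shows that the gradient of $F_N$ is small, and concludes by concentration of measure.
\end{itemize}

\section{Preliminaries: concentration and counting bounds}

\subsection{Conditional concentration}
Let $\E_L$ denote the integration in $(1-\Pi_L)\phi$, with $\Pi_L\phi$ fixed. Put $\Lambda_L=\langle k\rangle^{-s}(1-\Pi_L)$. For a real function $G$ on $K_R$, let $|\nabla_LG|=\|DG\,\Lambda_L\|_{L^2\to\R}$.

The law of $(1-\Pi_L)\phi$ is a Gaussian measure restricted to a convex set. It therefore satisfies the same logarithmic Sobolev inequality as the Gaussian itself, namely $\operatorname{Ent}(G^2)\leq\E_L|\nabla_LG|^2$; see \cite{BE,BL}. We need three standard consequences, valid for Lipschitz maps $Y$ with values in a Hilbert space and for real Lipschitz functions $G$:
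\begin{align}
\E_L\|Y\|^2&\leq\|\E_LY\|^2+\tfrac12\E_L\|DY\Lambda_L\|_{\HS}^2,\label{Poinc}\\
\E_L\e^{G-\E_LG}&\leq\E_L\e^{|\nabla_LG|^2},\label{BG}\\
\E_L\e^{G^2}&\leq\e^{2\E_LG^2}\qquad\text{if }|\nabla_LG|^2\leq\tfrac12.\label{AMS}
\end{align}
The first is the Poincar\'e inequality, applied to each coordinate of $Y$. For the other two see \cite[Section 2]{BG} and \cite{AMS}. In Section \ref{sec:fluct} we combine them as in \cite{BCG}.

\begin{lem}\label{lem:sum}
Suppose that $\E_{L(N)}G_N^2+|\nabla_{L(N)}G_N|^2\lesssim_RN^{-\beta}$ on $K_R$ for every $N$. Then $\E\exp\big(C^{-1}R^{-C}\sum_NG_N^2\big)\leq\e$.
\end{lem}

\begin{proof}
By \eqref{AMS}, $\E\exp(C^{-1}R^{-C}N^\beta G_N^2)\leq\e$. Apply H\"older's inequality with weights proportional to $N^{-\beta}$.
\end{proof}

\begin{definition}
Let $\mathcal H$ be one of the spaces $L^2(\T^2)$, $H^{2\gamma}(\R\times\T^2)$, $X^{\rho,b}$. A smooth map $Y:K_R\to\mathcal H$ is \emph{admissible} if it commutes with spatial translations and if, for each $j\geq0$,
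\[
\|D^jY(\phi)\|_{(H^{\sigma_0})^j\to\mathcal H}\leq C_jR^{C_j}\quad\text{on }K_R.
\]
\end{definition}

\begin{lem}\label{lem:local}
If $Y$ is admissible, then $\|(1-\Pi_{N/4})\E_{L(N)}Y\|_{\mathcal H}\lesssim_RN^{-s-1}$.
\end{lem}

\begin{proof}
Let $L=L(N)$. The law of $(1-\Pi_L)\phi$ is translation invariant, so
\[
\sT_y\E_LY=\E_L\big[Y\big(\sT_y\Pi_L\phi+(1-\Pi_L)\phi\big)\big].
\]
A derivative of order $j$ of $y\mapsto\sT_y\Pi_L\phi$ is $O(RL^j)$ in $H^{\sigma_0}$. By the chain rule, $\|\nabla_x^j\E_LY\|_{\mathcal H}\lesssim_RL^j$. The norm in the statement is thus $\lesssim_R(L/N)^j\leq N^{-\delta j}$. Choose $j\geq(s+1)/\delta$.
\end{proof}

\begin{lem}\label{lem:coef}
Let $Y$ be admissible with values in $H^{2\gamma}(\R\times\T^2)$, and assume that
\begin{equation}\label{L1}
\int_\R\|DY(t)\|_{L^2_x\to L^1_x}^2dt\lesssim_R1\quad\text{on }K_R.
\end{equation}
Then $\|DY_p\|_{\HS(L^2,L^2_t)}\lesssim_R1$ for all $p\in\Z^2$, and
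\[
\E_{L(M)}\|Y_p\|_{L^2_t}^2\lesssim_RM^{-2s+\beta}\qquad\text{for }M/2<|p|\leq M.
\]
\end{lem}

\begin{proof}
For fixed $t$, the map $DY_p(t)$ has rank at most two and norm at most $\|DY(t)\|_{L^2\to L^1}$. Integrating in $t$ gives the first bound. The second follows from \eqref{Poinc}, Lemma \ref{lem:local} and \eqref{param}.
\end{proof}

\subsection{A counting bound}
For a symbol $a(k,l)$ and a potential $V(t,x)$, set
\[
\bM_a^\pm[V]v=\sum_{k,l}a(k,l)\,V_{k\mp l}(t)\,(v_l(t))^\pm\,\e^{ik\cdot x}.
\]
For $p\in\Z^2\setminus\{0\}$, let $\gcd(p)$ be the greatest common divisor of its coordinates. Grouping the points according to its value gives
\begin{equation}\label{gcd}
\sum_{0<|p|\leq M}\gcd(p)\lesssim M^2\log(2M).
\end{equation}
Define
\[
\nu_N^+(0)=N^2,\qquad\nu_N^+(p)=1+\frac{N\gcd(p)}{|p|}\quad(p\neq0),\qquad\nu_N^-(p)=(N\langle p\rangle)^\beta.
\]

\begin{lem}\label{lem:HS}
Let $b_1>\frac12$ and $0<b_2\leq b_1$, with $b_2\neq\frac12$. If $|a(k,l)|\leq\alpha(k\mp l)\mathbf1_{\min(|k|,|l|)\leq4N}$, then
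\[
\|\bM_a^\pm[V]\|_{\HS(X^{0,b_1},X^{0,-b_2})}^2\lesssim N^{2(1-2b_2)_+}\sum_p\alpha(p)^2\nu_N^\pm(p)\|V_p\|_{L^2_t}^2.
\]
For $b_2=1-b$ the factor in front of the sum is $N^{8\beta}$.
\end{lem}

\begin{proof}
The squared norm is a constant multiple of
\[
\sum_{k,l}\iint\frac{|a(k,l)|^2|\widetilde V(\xi\mp\xi',k\mp l)|^2}{\langle\xi+|k|^2\rangle^{2b_2}\langle\xi'+|l|^2\rangle^{2b_1}}d\xi\,d\xi'
\lesssim\sum_p\int|\widetilde V(\zeta,p)|^2\sum_{k\mp l=p}\frac{|a(k,l)|^2}{\langle\zeta+|k|^2\mp|l|^2\rangle^{2b_2}}d\zeta.
\]
For fixed $p$, the inner sum has $O(N^2)$ terms. We claim that $|k|^2\mp|l|^2$ takes each integer value $O(\nu_N^\pm(p))$ times.

For the upper sign and $p\neq0$, the point $k$ lies on a line orthogonal to $p$, whose lattice points are $|p|/\gcd(p)$ apart. It also lies in one of two discs of radius $4N$. For the lower sign, $2k-p$ lies on a circle centered at the origin, of radius $O(N+|p|)$, and the divisor bound applies. This proves the claim.

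Finally, the sum of $\langle\zeta+j\rangle^{-2b_2}$ over $O(N^2)$ distinct integers $j$ is $O(N^{2(1-2b_2)_+})$.
\end{proof}

\section{Estimates for the linearized flow}\label{sec:linear}

\subsection{Basic identities}
For $\phi\in K_R$, set
\[
V=m\mathbf1_I|u|^{2m-2},\qquad W=(m-1)\mathbf1_I|u|^{2m-4}u^2,\qquad\bV v=-i\Pi_n(Vv+W\ov v).
\]
All operators act on functions with frequencies $|k|\leq n$. By Lemma \ref{lem:product}, \eqref{multi} and the choice of $\tau_R$,
\begin{equation}\label{VW}
\|V\|_{H^{2\gamma}(\R\times\T^2)}+\|W\|_{H^{2\gamma}(\R\times\T^2)}\leq1,
\end{equation}
and $\cI\bV$ has norm at most $\frac12$ on $X^{0,b}$ and on $X^{\sigma_0,b}$. Put $\cR=(1-\cI\bV)^{-1}$. Differentiating \eqref{fixed} gives
\[
\cS:=Du=\cR\cS_0,\qquad\bS h:=(\cS h)(\tau),\qquad\|\cS\|_{L^2\to X^{0,b}}+\|\bS\|_{L^2\to L^2}\lesssim1.
\]
For $j\geq2$, $D^ju$ is obtained by applying $\cR\cI\Pi_n$ to a linear combination of products, as in \eqref{multi}, of derivatives of $u$ of order less than $j$. By induction, $u$ is admissible in $X^{\sigma_0,b}$. Consequently $u(\tau)$ is admissible in $L^2$, and $V,W$ are admissible in $H^{2\gamma}(\R\times\T^2)$.

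Write $(\bS h)_k=\sum_l(A_{kl}h_l+B_{kl}\ov{h_l})$ and $\pi_{kl}=|A_{kl}|^2-|B_{kl}|^2$. For a real multiplier $a$,
\begin{equation}\label{entries}
\begin{split}
\|[\bS,a]\|_\HS^2&=2\sum_{k,l}|a(k)-a(l)|^2\big(|A_{kl}|^2+|B_{kl}|^2\big),\\
\|[\bS,ia]\|_\HS^2&\geq2\sum_{k,l}|a(k)+a(l)|^2|B_{kl}|^2.
\end{split}
\end{equation}

\begin{lem}\label{lem:symp}
We have $\bS^*i\bS=\bS i\bS^*=i$, and $\sum_k\pi_{kl}=\sum_l\pi_{kl}=1$.
\end{lem}

\begin{proof}
On $I$, the function $v=\cS h$ solves $\partial_tv=i\Delta v+\bV v$. The operators $\Delta$ and $i\bV(t)$ are symmetric, so $(iv,v')$ is constant for any two solutions $v,v'$. This is the first identity. The second follows by taking inverses.

The block $z\mapsto A_{kl}z+B_{kl}\ov z$ has determinant $\pi_{kl}$. Every real linear map $U$ of $\mathbb C$ satisfies $U^*iU=UiU^*=(\det U)i$. The diagonal blocks of the two identities therefore give the two sums.
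\end{proof}

\subsection{An arithmetic norm of the potential}
Define
\[
\cG^2=\sum_{p\neq0}\gcd(p)|p|^\gamma\|V_p\|_{L^2_t}^2.
\]

\begin{lem}\label{lem:G}
The potential $V$ satisfies \eqref{L1}, and $\E\exp(C^{-1}R^{-C}\cG^2)\leq\e$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{DV}
DV[h]=\mathbf1_I\operatorname{Re}\big(g(u)\,\cS h\big),
\end{equation}
where $g$ is a homogeneous polynomial of degree $2m-3$ in $u,\ov u$. By Lemma \ref{lem:product}(a), $\|g(u)\|_{L^r_{t,x}}\lesssim_R1$ for $r=\frac{4m-4}{2m-3}>2$. Since $\|\cS h\|_{L^\infty_tL^2_x}\lesssim\|h\|_{L^2}$, this proves \eqref{L1}. Together with Bernstein's inequality it also gives
\[
\|\Pi_MDV[h]\|_{L^2_{t,x}}^2\lesssim_RM^{4/r}\|h\|_{L^2}^2=M^{1+s_c}\|h\|_{L^2}^2.
\]
Let $\cG_M^2$ be the part of $\cG^2$ with $M/2<|p|\leq M$. As $\gcd(p)\leq M$ there, the last bound yields
\[
|\nabla_{L(M)}\cG_M|^2\lesssim_RM^{1+\gamma}M^{1+s_c}M^{-2s+\beta}.
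\]
Lemma \ref{lem:coef} and \eqref{gcd} yield
\[
\E_{L(M)}\cG_M^2\lesssim_RM^{2+\gamma-2s+\beta}\log(2M).
\]
By \eqref{param}, both quantities are $\lesssim_RM^{-\beta}$. We conclude by Lemma \ref{lem:sum}.
\end{proof}

\subsection{Commutator estimates}
An \emph{$N$-symbol} is a real even function $a$, supported in $|k|\leq4N$, such that $|a(k)-a(l)|\lesssim\min(1,|k-l|/N)$. It is \emph{annular} if it vanishes for $|k|\leq N/4$. For $N\geq2$, $f_N$ is an annular $N$-symbol. We shall also use the $N$-symbol
\[
\chi_N(k)=(4-|k|/N)_+.
\]

\begin{prop}\label{prop:comm}
For every $N$-symbol $a$,
\begin{equation}\label{comm1}
\|[\bS,a]\|_\HS^2\lesssim\|[\cS,a]\|_{\HS(L^2,X^{0,b})}^2\lesssim N^{-2\beta}(1+\cG^2).
\end{equation}
If $a$ is annular, then also
\begin{equation}\label{comm2}
\|[\bS,ia]\|_\HS^2\lesssim N^{-2\beta}(1+\cG^2),\qquad\|[\bS,ia]\|_{L^2\to L^2}\lesssim N^{-\beta}.
\end{equation}
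\end{prop}

\begin{proof}
Multipliers commute with $\cS_0$ and $\cI$, so $[\cS,a]=\cR\cI[\bV,a]\cS$. Moreover
\[
[\bV,a]=-i\Pi_n\big(\bM_d^+[V]+\bM_d^-[W]\big),\qquad d(k,l)=a(l)-a(k).
\]
Since $a$ is even, $|d(k,l)|\lesssim\min(1,|k\mp l|/N)$ for both signs. In particular $p=0$ does not contribute. For $x>0$, both $\min(1,x)^2$ and $x^{-1}\min(1,x)^2$ are at most $x^\gamma$. Hence Lemma \ref{lem:HS} and \eqref{VW} give
\begin{equation}\label{Md}
\|\bM_d^+[V]\|_{\HS(X^{0,b},X^{0,b-1})}^2+\|\bM_d^-[W]\|_{\HS(X^{0,b},X^{0,b-1})}^2\lesssim N^{9\beta-\gamma}(1+\cG^2).
\end{equation}
This proves \eqref{comm1}.

By Lemma \ref{lem:symp}, $[\bS,ia]=-\bS i(\bS^*a\bS-a)$. It thus suffices to prove the bounds \eqref{comm2} for $\bS^*a\bS-a$. Let $v=\cS h$ and $v'=\cS h'$. Differentiating $(av,v')$ in time, we find
\[
\big((\bS^*a\bS-a)h,h'\big)=\int_\R\big(i\bM_d^+[V]v-i\bM_{d'}^-[W]v,\,v'\big)dt,\qquad d'(k,l)=a(k)+a(l).
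\]
Since $\cS:L^2\to X^{0,b}$ is bounded, it remains to estimate $\bM_d^+[V]$ and $\bM_{d'}^-[W]$ as operators from $X^{0,b}$ to $X^{0,-b}$. The norms in Lemma \ref{lem:product}(b) and Lemma \ref{lem:HS} depend only on the moduli of space-time Fourier transforms. We may therefore bound the kernels pointwise.

The Hilbert--Schmidt norm of $\bM_d^+[V]$ is controlled by \eqref{Md}. As $|d(k,l)|\lesssim(|k-l|/N)^\gamma$, its operator norm is $O(N^{-\gamma})$, by Lemma \ref{lem:product}(b) and \eqref{VW}.

On the support of $d'$ we have $|k|^2+|l|^2\geq N^2/16$, because $a$ is annular. Hence, for all $\xi,\xi'\in\R$,
\[
|d'(k,l)|\lesssim N^{-2\beta}\langle\xi+|k|^2\rangle^\beta\langle\xi'+|l|^2\rangle^\beta\langle\xi+\xi'\rangle^\beta\,\mathbf1_{\min(|k|,|l|)\leq4N}.
\]
So we gain a factor $N^{-2\beta}$ if we replace $b$ by $b-\beta>\frac12$ on both sides and $W$ by $\langle\partial_t\rangle^\beta W$. The latter is bounded in $L^2_tH^\gamma_x$ by \eqref{VW}. Lemma \ref{lem:product}(b) then bounds the operator norm of $\bM_{d'}^-[W]$ by $CN^{-2\beta}$. Lemma \ref{lem:HS} bounds its squared Hilbert--Schmidt norm by $CN^{-3\beta}$.
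\end{proof}

\section{Energy increment I: The conditional mean}\label{sec:mean}

In this section and the next, $f=f_N$ and $L=L(N)$, and $N$ is large enough that $L<N/4$.

\begin{prop}\label{prop:mean}
We have $\E_LF_N\leq CR^CN^{-\beta}(1+\E_L\cG^2)$.
\end{prop}

\begin{proof}
All sums run over $|k|,|l|\leq n$, and we identify radial functions with their profiles. Put $c(r)=\langle\max(r,L)\rangle^{-2s}$. Then $\Lambda_L^2\leq c\leq L^{-2s}$, and $c(l)=\langle l\rangle^{-2s}$ on the support of $f$.

\smallskip
\noindent{\bf Step 1: The initial datum.}
Since $\sigma<s-1$, Markov's inequality with a high moment gives $\mu_s(\|P_M\phi\|_{H^\sigma}>1)\lesssim M^{-8}$. Let $l$ be a frequency of the block $P_M$. By the independence of the blocks and the Cauchy--Schwarz inequality,
\[
\E|\phi_l|^2\geq\int|\phi_l|^2\mathbf1_{\|P_M\phi\|_{H^\sigma}\leq R}\,d\mu_s\geq\langle l\rangle^{-2s}(1-CM^{-4}).
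\]
Therefore
\begin{equation}\label{lower}
\E_L(f\phi,\phi)\geq\sum_lf(l)c(l)-CN^{-2s-2}.
\end{equation}

\noindent{\bf Step 2: The Poincar\'e inequality.}
Apply \eqref{Poinc} to $Y=f^{1/2}u(\tau)$, and Lemma \ref{lem:local} to $u(\tau)$. Since $|A_{kl}|^2+|B_{kl}|^2=\pi_{kl}+2|B_{kl}|^2$, we get
\begin{equation}\label{upper}
\E_L(fu(\tau),u(\tau))\leq CR^CN^{-2s-2}+\E_L\sum_{k,l}f(k)c(l)\big(\pi_{kl}+2|B_{kl}|^2\big).
\end{equation}
Let $a$ be a nonnegative annular $N$-symbol equal to $1$ on the support of $f$. By \eqref{entries},
\begin{equation}\label{Bpart}
\sum_{k,l}f(k)c(l)|B_{kl}|^2\lesssim L^{-2s}\|[\bS,ia]\|_\HS^2.
\end{equation}

\noindent{\bf Step 3: The cancellation.}
By Lemma \ref{lem:symp}, $\sum_k\pi_{kl}=1$, and $\sum_{k,l}\pi_{kl}(\Psi(k)-\Psi(l))=0$ for every function $\Psi$. The choice $\Psi(k)=\int_0^{|k|}c(r)f'(r)dr$ gives
\begin{equation}\label{cancel}
\sum_{k,l}f(k)c(l)\pi_{kl}-\sum_lf(l)c(l)=\sum_{k,l}\pi_{kl}\int_{|l|}^{|k|}\big(c(|l|)-c(r)\big)f'(r)\,dr.
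\end{equation}
Only $r\leq2N$ contributes to the integral, and $|f'|\lesssim|\chi_N'|$. If $r\leq2N$ lies between $|l|$ and $|k|$, then
\[
|c(|l|)-c(r)|\lesssim L^{-2s}\min\Big(1,\frac{|\,|l|-r|}L\Big)\leq NL^{-2s-1}|\chi_N(|l|)-\chi_N(r)|.
\]
Since $\chi_N$ is monotone, the integral in \eqref{cancel} is $O(NL^{-2s-1}|\chi_N(k)-\chi_N(l)|^2)$. By \eqref{entries}, the right side of \eqref{cancel} is thus $O(NL^{-2s-1}\|[\bS,\chi_N]\|_\HS^2)$.

Combining \eqref{lower}--\eqref{cancel}, we obtain
\[
\E_LF_N\leq CR^CN^{-2}+C(N/L)^{2s+1}\,\E_L\big(\|[\bS,ia]\|_\HS^2+\|[\bS,\chi_N]\|_\HS^2\big).
\]
Proposition \ref{prop:comm} and \eqref{param} complete the proof.
\end{proof}

\section{Energy increment II: Fluctuations}\label{sec:fluct}

\subsection{The gradient of $F_N$}
For a function $Y$ of $\phi$, put $\sX Y=DY[if\phi]$. This is the derivative along the rotations $\phi\mapsto\e^{i\vartheta f}\phi$. These rotations preserve the conditioned measure and fix $\Pi_L\phi$. Hence
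\begin{equation}\label{meanzero}
\E_L\sX Y=0.
\end{equation}
Set
\[
Z=\sX(u(\tau))-ifu(\tau)=\bS(if\phi)-ifu(\tau).
\]
By Lemma \ref{lem:symp}, $\bS^*iZ=\bS^*fu(\tau)-f\phi$. Therefore
\begin{equation}\label{grad}
DF_N[h]=2N^{2s}(iZ,\bS h).
\end{equation}

\begin{prop}\label{prop:Z}
On $K_R$ we have
\[
\|DZ\|_{L^2\to L^2}\lesssim_RN^{-\beta},\qquad\E_L\|Z\|_{L^2}^2\lesssim_RL^{-2s}N^{-2\beta}(1+\E_L\cG^2).
\]
\end{prop}

\begin{proof}
{\bf Step 1: The operator norm.}
Let $V'=\sX V$, $W'=\sX W$ and $\bV'=\sX\bV$. Then
\[
DZ=[\bS,if]+\sX\bS,\qquad\sX\cS=\cR\cI\bV'\cS.
\]
On $K_R$ we have $\|f\phi\|_{H^{\sigma_0}}\lesssim RN^{\sigma_0-\sigma}\leq RN^{-\gamma}$. Since $V$ and $W$ are admissible, Lemma \ref{lem:product}(b) gives
\begin{equation}\label{Vprime}
\|V'\|_{H^{2\gamma}}+\|W'\|_{H^{2\gamma}}+\|\bV'\|_{X^{0,b}\to X^{0,b-1}}+\|\sX\cS\|_{L^2\to X^{0,b}}\lesssim_RN^{-\gamma}.
\end{equation}
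Together with \eqref{comm2}, this proves the first estimate.

\smallskip
\noindent{\bf Step 2: The Fourier coefficients of $V'$.}
The map $V'$ is admissible, uniformly in $N$. By \eqref{DV},
\[
DV'[h]=\mathbf1_I\operatorname{Re}\Big(g(u)\cS(ifh)+\sX(g(u))\,\cS h+g(u)(\sX\cS)h\Big).
\]
Both $u$ and $\sX u$ have norm $\lesssim_R1$ in $X^{\sigma_0,b}\subset L^{4m-4}$. So $g(u)$ and $\sX(g(u))$ have norm $\lesssim_R1$ in $L^2(I\times\T^2)$. In view of \eqref{Vprime}, $V'$ satisfies \eqref{L1}. We claim that
\begin{equation}\label{coefprime}
\E_L\|V'_p\|_{L^2_t}^2\lesssim_R\max(N,|p|)^{-2s+\beta},\qquad p\in\Z^2.
\end{equation}
For $|p|\leq N$, use \eqref{Poinc}, \eqref{meanzero} and the first bound of Lemma \ref{lem:coef}. For $M/2<|p|\leq M$ with $M>N$, use the second bound of Lemma \ref{lem:coef} and the identity $\E_L=\E_L\E_{L(M)}$.

\smallskip
\noindent{\bf Step 3: The Hilbert--Schmidt norm.}
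Let $M>L$. By Lemma \ref{lem:HS} and \eqref{Vprime},
\[
\|\bV'\chi_M\|_{\HS(X^{0,b},X^{0,b-1})}^2\lesssim_RM^{9\beta}\Big(N^{-2\gamma}+M^2\|V_0'\|_{L^2_t}^2+M\sum_{p\neq0}\frac{\gcd(p)}{|p|}\|V_p'\|_{L^2_t}^2\Big).
\]
By \eqref{coefprime}, \eqref{gcd} and \eqref{param}, the conditional expectation of the right side is
\[
\lesssim_RM^{9\beta}\big(N^{-2\gamma}+(M^2+MN)N^{-2s+2\beta}\big)\lesssim M^{9\beta}(M/L)^2N^{-2\gamma}.
\]
Next write
\[
(\sX\cS)\chi_M=\cR\cI\big(\bV'\chi_M\cS+\bV'[\cS,\chi_M]\big).
\]
The second term is controlled by \eqref{Vprime} and \eqref{comm1}. Since $\chi_M\geq1$ for $|k|\leq M$, we obtain
\begin{align*}
\E_L\|(\sX\bS)\Lambda_L\|_\HS^2&\lesssim\sum_{M>L}M^{-2s}\,\E_L\|(\sX\cS)\chi_M\|_{\HS(L^2,X^{0,b})}^2\\
&\lesssim_RN^{-2\gamma}\sum_{M>L}M^{-2s}\big(M^{9\beta}(M/L)^2+\E_L\cG^2\big)\\
&\lesssim L^{-2s}N^{-\gamma}(1+\E_L\cG^2).
\end{align*}
The series converges because $2-2s+9\beta<0$. With \eqref{comm2} we deduce that
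\[
\E_L\|DZ\Lambda_L\|_\HS^2\lesssim_RL^{-2s}N^{-2\beta}(1+\E_L\cG^2).
\]
Finally, $\E_LZ=-if\,\E_Lu(\tau)$ by \eqref{meanzero}. This has norm $\lesssim_RN^{-s-1}$ by Lemma \ref{lem:local}. The second estimate now follows from \eqref{Poinc}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:energy}}
By \eqref{grad}, $|\nabla_LF_N|\leq G:=CN^{2s}L^{-s}\|Z\|_{L^2}$. Proposition \ref{prop:Z} and \eqref{param} give
\[
|\nabla_LG|^2\lesssim_RN^{-\beta},\qquad\E_LG^2\lesssim_RN^{-\beta}(1+\E_L\cG^2).
\]
Let $\kappa=N^{\beta/4}$ and $N>N_0:=C_1(qR)^{C_1}$, with $C_1$ large. Then $|\nabla_L(\kappa G)|^2\leq\frac12$. By \eqref{BG}, \eqref{AMS} and Proposition \ref{prop:mean},
\[
\E_L\e^{\kappa F_N}\leq\exp\big(\kappa\E_LF_N+2\kappa^2\E_LG^2\big)\leq\exp\big(CR^CN^{-\beta/2}(1+\E_L\cG^2)\big).
\]
Jensen's inequality and Lemma \ref{lem:G} then give $\E\exp(N^{\beta/4}F_N)\leq\e^2$ for $N>N_0$.

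For $C_1$ large we also have $\sum_{N>N_0}qN^{-\beta/4}\leq1$. H\"older's inequality thus gives
\[
\E\exp\Big(q\sum_{N>N_0}F_N\Big)\leq\e^2.
\]
The remaining terms satisfy $\sum_{N\leq N_0}F_N\leq CN_0^{2s}\|u(\tau)\|_{L^2}^2\leq CN_0^{2s}R^2$. This proves Proposition \ref{prop:energy}, and with it Theorem \ref{thm:qi}.\qed

\section{Global nonlinear smoothing and its optimality}

\subsection{Smoothing on a short interval}
For a solution of \eqref{fixed}, put $\theta(t)=\int_0^tV_0\,dt'$ and $w=\e^{i\theta}u-\cS_0\phi$. When $n=\infty$, this agrees with \eqref{defw} on $I$.

\begin{prop}\label{prop:localsmooth}
For $n=\infty$ we have $\int_{B_R}\exp\big(C^{-1}R^{-C}\|w\|_{X^{s_1,b}}^2\big)d\mu_s\leq\e$.
\end{prop}

\begin{proof}
First let $n<\infty$. The bounded functions of $t$ with derivative in $L^2(\R)$ form a Banach algebra. It acts by multiplication on $L^2(\R)$ and $H^1(\R)$, hence on $X^{0,b}$ and $X^{0,b-1}$ by interpolation and duality. The norm of $\theta$ in this algebra is $O(\|V_0\|_{L^2_t})$. It follows that $w$ is admissible in $X^{0,b}$.

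Duhamel's formula for $\e^{i\theta}\cS h$ gives
\[
Dw[h]=\cI\,\e^{i\theta}(\bV+iV_0)\cS h+i\,D\theta[h]\,\e^{i\theta}u.
\]
In $\bV+iV_0$ the zero mode of $V$ has been removed, and $\nu_N^+(p)\leq2N$ for $p\neq0$. Lemma \ref{lem:HS} and \eqref{VW} therefore give
\[
\|P_N(\bV+iV_0)\|_{\HS(X^{0,b},X^{0,b-1})}^2\lesssim N^{1+8\beta}.
\]
The second term of $Dw$ has Hilbert--Schmidt norm $\lesssim_R\|DV_0\|_{\HS(L^2,L^2_t)}\lesssim_R1$, by Lemmas \ref{lem:coef} and \ref{lem:G}. Thus $\|P_NDw\|_{\HS(L^2,X^{0,b})}^2\lesssim_RN^{1+8\beta}$.

Set $G_N=N^{s_1}\|P_Nw\|_{X^{0,b}}$. By \eqref{Poinc}, Lemma \ref{lem:local} and \eqref{param},
\[
\E_{L(N)}G_N^2+|\nabla_{L(N)}G_N|^2\lesssim_RN^{2s_1-2s+1+9\beta}\leq N^{-\beta}.
\]
For $N=1$ this is immediate from admissibility. Lemma \ref{lem:sum} now gives the desired bound for the truncated system on $K_R$, uniformly in $n$.

For $\phi\in B_R$, the truncated $w$ with datum $\Pi_n\phi\in K_R$ converges to $w$ in $X^{0,b}$. The claim follows from the lower semicontinuity of the norm and Fatou's lemma.
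\end{proof}

\subsection{Smoothing for long times}
From now on $n=\infty$.

\begin{proof}[Proof of the upper bounds in Theorems \ref{thm:lifespan} and \ref{thm:smoothing}]
For an integer $R\geq1$, take $\tau=\tau_R$ and define
\[
A_R=\{\phi\in B_R:\|w\|_{X^{s_1,b}}>C_2R^{C_2}\},\qquad\mathcal E_R=\bigcup_{0\leq j\leq R/\tau}\Sigma_{R,j\tau}\cap\Phi_{j\tau}^{-1}A_R.
\]
By \eqref{transport} with $q=1$ and Proposition \ref{prop:localsmooth},
\[
\mu_s(\mathcal E_R)\leq(1+R/\tau)\,\e^{CR^C}\mu_s(A_R)^{1/2}\leq\e^{-R}
\]
if $C_2$ is large. By the Borel--Cantelli lemma, almost every $\phi$ lies outside $\mathcal E_R$ for all $R\geq R_0(\phi)$.

Fix such a $\phi$ and a time $T$ in its lifespan. Let $R$ be the least integer larger than $R_0(\phi)$, $T$ and $\sup_{[0,T]}\|u\|_{H^\sigma}$. Then $u(j\tau)\in B_R\setminus A_R$ whenever $j\tau\leq T$. By \eqref{defw},
\[
w[\phi](t_0+t)=\e^{it\Delta}w[\phi](t_0)+\e^{i\theta(t_0)}\,w[u(t_0)](t).
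\]
Use this identity at the times $t_0=j\tau$. It shows that $w\in C([0,T];H^{s_1})$, with norm at most $C(1+R/\tau_R)R^{C_2}\leq CR^{C_0}$. This is the bound of Theorem \ref{thm:lifespan}.

Under the assumptions of Theorem \ref{thm:smoothing}, choose any $\sigma$ with $s_c<\sigma<\min(1,s-1)$. If $s>2$, the solution is global and bounded in $H^1$. If $m=2$, it is global and $\|u(t)\|_{H^\sigma}\leq C(\phi)(1+|t|)$, by Theorem \ref{thm:HK} and Proposition \ref{prop:growth}. In both cases (i) follows.
\end{proof}

\subsection{Lack of further regularization}
Let $\Gamma_N=\{(0,l)\in\Z^2:N/2<l\leq N\}$. We call $\phi$ \emph{nondegenerate} if $\int|\phi|^{2m-2}\e^{-ix_1}dx\neq0$. This integral is continuous on $H^\sigma$, since $H^\sigma\subset L^{2m-2}$.

\begin{lem}\label{lem:line}
Let $\phi\in B_R$ be nondegenerate, and let $I=[0,\tau]$ with $0<\tau\leq\tau_R$. Suppose that $h_N\neq0$ has frequencies in $\Gamma_N$, that $\phi+h_N\in B_R$, and that $\|h_N\|_{H^\sigma}\to0$. Then
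\[
\liminf_{N\to\infty}\ \|h_N\|_{L^2}^{-1}\,\big\|(1-\Pi_{N/4})\big(w[\phi+h_N]-w[\phi]\big)\big\|_{L^2(I\times\T^2)}>0.
\]
\end{lem}

\begin{proof}
Suppose that the quantity tends to zero along a subsequence. Let $u,\theta,V,W$ correspond to $\phi$, and $u^N,\theta^N$ to $\phi+h_N$. Set
\[
v^N=\frac{u^N-u}{\|h_N\|_{L^2}},\qquad z^N=\frac{\cS_0h_N}{\|h_N\|_{L^2}},\qquad y^N=\e^{i\theta}v^N-z^N.
\]
Then $v^N=z^N-i\cI(V^Nv^N+W^N\ov{v^N})$, where $V^N,W^N$ are the averages of the potentials over the segment from $u$ to $u^N$. They converge to $V,W$ in $H^{2\gamma}(\R\times\T^2)$. Hence $v^N$ and $y^N$ are bounded in $X^{0,b}$, and $\|\theta^N-\theta\|_{L^\infty}=O(\|h_N\|_{L^2})$.

We have
\[
w[\phi+h_N]-w[\phi]=\|h_N\|_{L^2}\,y^N+(\e^{i\theta^N}-\e^{i\theta})u^N,
\]
and $u^N$ is bounded in $X^{\sigma,b}$. Our assumption therefore implies that
\begin{equation}\label{yN}
(1-\Pi_{N/4})y^N\to0\quad\text{in }L^2(I\times\T^2).
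\end{equation}
On $I$,
\begin{equation}\label{eqy}
(i\partial_t+\Delta)y^N=(V^N-\theta')(z^N+y^N)+\e^{2i\theta}W^N\big(\ov{z^N}+\ov{y^N}\big).
\end{equation}
The function $z^N$ does not depend on $x_1$, so $\e^{i(x_1-t)}z^N$ is again a free solution on $I$. For a real $\psi\in C_c^\infty(0,\tau)$, put $\zeta^N=\psi(t)\e^{i(x_1-t)}z^N$, and integrate \eqref{eqy} against $\ov{\zeta^N}$. After an integration by parts, the left side tends to zero by \eqref{yN}.

For the right side, consider the linear forms that send $U\in L^2_tH^\gamma_x$ to
\[
\iint U\,(y^N)^\pm\,\ov{\zeta^N},\qquad\iint U\,\ov{z^N}\,\ov{\zeta^N},\qquad\iint U\psi\,\e^{-i(x_1-t)}\big(|z^N|^2-1\big).
\]
They are uniformly bounded by Lemma \ref{lem:product}(b). We claim that they tend to zero for each $U$. By density it suffices to take $U=a(t)\e^{ip\cdot x}$ with $a\in C_c^\infty(\R)$. The first forms then tend to zero by \eqref{yN}. The second vanishes for large $N$, because $(z^N)^2$ has spatial frequencies larger than $N$. For the third, each Fourier coefficient of $|z^N|^2-1$ is, on $I$, a sum of exponentials $\e^{ijt}$ with $|j|\geq N$, whose coefficients have $\ell^1$ norm at most one. This proves the claim.

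Passing to the limit, we obtain $\int\psi(t)\e^{it}V_{(1,0)}(t)\,dt=0$ for every $\psi$. The function $V_{(1,0)}$ is continuous on $I$, so it vanishes at $t=0$. This contradicts the nondegeneracy of $\phi$.
\end{proof}

\begin{lem}\label{lem:flip}
Let $r>0$. Let $\mathbb P$ be a Borel probability measure on $H^\sigma$ which is invariant under the maps $\iota_N\phi=\phi-2\Pi_{\Gamma_N}\phi$, $N\geq2$. Assume that, almost surely, $\phi$ is nondegenerate and $\liminf_NN^r\|\Pi_{\Gamma_N}\phi\|_{L^2}>0$. Then, almost surely, $w\notin L^2([0,T];H^r)$ for every $T>0$ in the lifespan.
\end{lem}

\begin{proof}
Otherwise there are $R$ and $\tau\leq\tau_R$ such that $A=\{\phi\in B_R:w\in L^2(I;H^r)\}$ has positive probability. Let $a_N=N^r\|(1-\Pi_{N/4})w\|_{L^2(I\times\T^2)}$ on $A$, and $a_N=0$ elsewhere. Then $a_N\to0$ pointwise. By invariance, $a_N\circ\iota_N\to0$ in probability.

Moreover $\mathbf1_A\circ\iota_N\to\mathbf1_A$ in probability. Indeed, $\iota_N\phi\to\phi$ in $H^\sigma$, and $\mathbf1_A$ can be approximated in $L^1(\mathbb P)$ by bounded continuous functions.

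Along a subsequence, almost every $\phi\in A$ thus satisfies $\iota_N\phi\in A$ for large $N$, and $a_N(\phi)+a_N(\iota_N\phi)\to0$. This contradicts Lemma \ref{lem:line} with $h_N=-2\Pi_{\Gamma_N}\phi$.
\end{proof}

\begin{proof}[End of the proof of Theorems \ref{thm:lifespan} and \ref{thm:smoothing}]
We apply Lemma \ref{lem:flip} with $\mathbb P=\mu_s$ and $r=s-\frac12$. We have
\[
N^{2s-1}\|\Pi_{\Gamma_N}\phi\|_{L^2}^2\gtrsim\frac1N\sum_{k\in\Gamma_N}|g_k|^2,
\]
and the right side tends to $\frac12$ almost surely.

To check nondegeneracy, freeze all Fourier coefficients except $\phi_0$ and $\phi_{(1,0)}$. Then $\int|\phi|^{2m-2}\e^{-ix_1}dx$ is a polynomial in their real and imaginary parts. Its homogeneous part of top degree is positive at $\phi_0=\phi_{(1,0)}=1$. So it vanishes only on a null set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lack}]
Choose $s_c<\sigma<\min(1,\rho)$. The parameters $s$ and $s_1$ play no role in Lemmas \ref{lem:line} and \ref{lem:flip}, so any admissible values will do. Let $\mathbb P$ be the law of
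\[
\phi=1+\e^{ix_1}+\epsilon\sum_{j\geq1}\pm\,j^{-1}2^{-j\rho}\e^{i2^jx_2}\in H^\rho,
\]
with independent uniform signs. For small $\epsilon>0$, all these functions are nondegenerate. Lemma \ref{lem:flip} applies for every $r>\rho$. Letting $r$ decrease to $\rho$ along a sequence, we see that almost every choice of signs has the required property.
\end{proof}

\appendix

\section{Polynomial bounds for the cubic equation below $H^1$}

We combine the $I$-method \cite{CKSTT} with the space-time bound of Theorem \ref{thm:HK}. The scheme is that of \cite{CGT}, where a Morawetz estimate on $\R^2$ supplies the space-time bound. On $\T^2$, the $I$-method without this input reaches $\sigma>\frac35$; see \cite{Sch}.

\begin{prop}\label{prop:growth}
Let $m=2$, $0<\sigma<1$ and $a>1-\sigma$. Then $\|u(t)\|_{H^\sigma}\leq C(1+|t|)^a$, where $C$ depends only on $\sigma$, $a$ and an upper bound for $\|\phi\|_{H^\sigma}$.
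\end{prop}

\begin{proof}
In this proof, constants may depend on the bound for $\|\phi\|_{H^\sigma}$, and the parameters $\gamma,b$ are chosen afresh. By persistence of regularity and continuous dependence, we may assume that $u$ is smooth. Fix $0<\epsilon<\sigma/10$, let $N$ be large, and put
\[
J(k)=\min\big(1,(N/|k|)^{1-\sigma}\big),\qquad\lambda=N^{1-\sigma},\qquad\omega(k)=1+\lambda^{-1}|k|J(k).
\]
This $\omega$ is the weight in \eqref{diff} with $\rho=\sigma$, and $\langle k\rangle^\sigma\lesssim\lambda^\sigma\omega(k)$. By the Gagliardo--Nirenberg inequality, $H[J\phi]\leq K\lambda^2$ for some $K\geq1$ independent of $N$. By conservation of mass,
\begin{equation}\label{boot}
H[Ju(t)]\leq2K\lambda^2\quad\Longrightarrow\quad\|\omega u(t)\|_{L^2}\lesssim1,\quad\|u(t)\|_{H^\sigma}\lesssim\lambda^\sigma.
\end{equation}

\noindent{\bf Step 1: A local bound.}
Let $I=[t_0,t_1]$ with $|I|\leq1$. Assume that $H[Ju(t_0)]\leq2K\lambda^2$ and $\|u\|_{L^4(I\times\T^2)}\leq N^{-\epsilon/5}$. Translate time so that $t_0=0$. Put $\vartheta=\epsilon/20$, $\gamma=\vartheta\gamma_0(\sigma)$ and $b=1-b'(\gamma)$. For $t\in I$, let
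\[
u^t=\cS_0u(0)-i\cI\big(\mathbf1_{[0,t]}|u|^2u\big),\qquad A(t)=\|\omega u^t\|_{X^{0,b}}.
\]
Then $u^t=u$ on $[0,t]$, the function $A$ is continuous, and $A(0)\lesssim1$.

Let $u_1,u_2$ be spatial translates of $u^t$. Interpolating between the $L^2_{t,x}$ bound from H\"older's inequality and Lemma \ref{lem:product}(a), we get
\[
\|\mathbf1_{[0,t]}u_1^\pm u_2^\pm\|_{L^2_tH^\gamma_x}\lesssim N^{-2\epsilon(1-\vartheta)/5}(NA(t))^{2\vartheta}\leq N^{-\epsilon/5}A(t)^{2\vartheta}.
\]
By \eqref{diff} and Lemma \ref{lem:product}(b), it follows that $A(t)\lesssim1+N^{-\epsilon/5}A(t)^{1+2\vartheta}$. For large $N$, continuity gives $A(t_1)\lesssim1$. In the next step we write $u$ for $u^{t_1}$.

\smallskip
\noindent{\bf Step 2: Almost conservation.}
With $\mathcal C=|Ju|^2Ju-J(|u|^2u)$, we have on $I$
\begin{equation}\label{dH}
\frac d{dt}H[Ju]=(\mathcal C,i\Delta Ju)-\big(\mathcal C,iJ(|u|^2u)\big).
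\end{equation}
Label the three input frequencies of $\mathcal C$ so that $|k_1|\geq|k_2|\geq|k_3|$, and let $k$ be the output frequency. Then
\begin{align*}
|k|\,\big|J(k_1)J(k_2)J(k_3)-J(k)\big|&\lesssim|k_1|J(k_1)\min(1,|k_2|/N)\\
&\lesssim\lambda N^{-\sigma+2\epsilon}\,\omega(k_1)\omega(k_2)\langle k_2\rangle^{-\epsilon}\langle k_3\rangle^{-\epsilon}.
\end{align*}
If $|k_2|\geq N/10$, the first inequality holds because $rJ(r)$ is increasing and doubling. Otherwise $J(k_2)=J(k_3)=1$, the left side vanishes unless $|k_1|\geq N/2$, and the mean value theorem applies.

By \eqref{Str}, the product of two functions of $X^{\epsilon,b}$, or of their conjugates, lies in $L^2_tH^{\epsilon/2}_x$. Lemma \ref{lem:product}(b) therefore gives $\|\nabla\mathcal C\|_{X^{0,-b''}}\lesssim\lambda N^{-\sigma+2\epsilon}$ with $b''=b'(\epsilon/2)<\frac12$. Sharp time cutoffs are bounded on $X^{0,b''}$, and $\|\nabla Ju\|_{X^{0,b}}\lesssim\lambda$. So the integral of the first term of \eqref{dH} over any subinterval of $I$ is $O(\lambda^2N^{-\sigma+2\epsilon})$.

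For the second term, let $N_1\geq N_2\geq N_3$. Place the first two factors below in $L^4_{t,x}$ and the third in $L^\infty_tL^2_x$. Bernstein's inequality, applied to the output or to the third factor, gives
\[
\Big\|P_M\prod_{j=1}^3(P_{N_j}u)^\pm\Big\|_{L^2_{t,x}}\lesssim\frac{N_1^\epsilon\min(M,N_3)}{\omega(N_1)\omega(N_3)}.
\]
Moreover $J(M)\min(M,N_3)\leq N_3J(N_3)\leq\lambda\omega(N_3)$. Hence each dyadic piece of $J(|u|^2u)$, and likewise of $|Ju|^2Ju$, is $O(\lambda N_1^\epsilon/\omega(N_1))$ in $L^2_{t,x}$. Only $M\lesssim N_1$ occurs, and only $N_1\gtrsim N$ contributes to $\mathcal C$. Summing, we get
\[
\|J(|u|^2u)\|_{L^2_{t,x}}\lesssim\lambda N^{2\epsilon},\qquad\|\mathcal C\|_{L^2_{t,x}}\lesssim\lambda N^{2\epsilon-\sigma}.
\]
Altogether, $H[Ju]$ varies by $O(\lambda^2N^{-\sigma+4\epsilon})$ on $I$.

\smallskip
\noindent{\bf Step 3: Iteration.}
Suppose that $H[Ju(j)]\leq2K\lambda^2$ at an integer time $j$. By \eqref{boot} and Theorem \ref{thm:HK},
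\[
\|u\|_{L^4([j,j+1]\times\T^2)}^4\lesssim\log N.
\]
For large $N$ we can thus split $[j,j+1]$ into $\lceil N^\epsilon\rceil$ intervals on which the $L^4$ norm is at most $N^{-\epsilon/5}$. As long as $H[Ju]\leq2K\lambda^2$, Step 2 shows that it increases by $O(\lambda^2N^{-\sigma+5\epsilon})$ per unit of time. This bound therefore persists up to time $N^{\sigma-6\epsilon}$. By \eqref{boot},
\[
\|u(t)\|_{H^\sigma}\lesssim N^{\sigma(1-\sigma)}\qquad\text{for }0\leq t\leq N^{\sigma-6\epsilon},
\]
for every large $N$. It remains to choose $\epsilon$ so that $\sigma(1-\sigma)\leq a(\sigma-6\epsilon)$.
\end{proof}

\end{document}
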